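\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Aut}{\operatorname{Aut}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A Lefschetz embedding theorem for ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth compact ball quotient, of any dimension, is embedded by its $12$-canonical linear system. For quotients of other irreducible bounded symmetric domains we obtain a bound that depends only on the rank.
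\end{abstract}

\maketitle

\section{Introduction}
A compact ball quotient is a complex manifold $\Gamma\backslash\mathbb B^n$, where $\Gamma$ is a torsion-free cocompact lattice in $PU(n,1)$. Curves of genus at least two and fake projective planes are examples. The canonical bundle $K$ is ample, so automorphic forms of large weight $m$ give a projective embedding, and a search for equations has to begin with a choice of $m$. Borisov and Keum \cite{BK} found equations of a fake projective plane with $m=2$, and by Reider's theorem \cite{Re} the value $m=3$ works whenever $n=2$.

\medskip
In higher dimension, the values of $m$ that we know from the literature depend either on $n$ or on $\Gamma$. The work of Angehrn and Siu \cite{AS}, combined with Castelnuovo--Mumford regularity, gives $m=O(n^3)$. The recent linear freeness bound of Han \cite{Han} and the proof of Fujita's freeness conjecture \cite{OA} improve this to $O(n^2)$. The results of \cite{HT,Ye,Wu,Me} give small $m$ when the injectivity radius or the systole is large, for instance after passing to a finite cover. Abelian varieties behave much better: by the theorem of Lefschetz, the cube of any ample line bundle is very ample, whatever the dimension and the lattice.

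\medskip
We prove here that ball quotients also have a universal exponent. The embedding is given by Poincar\'e series of polynomials, for which an effective bound was asked for in \cite[Problem 2]{Wu}. The argument applies to all irreducible symmetric domains and allows cusps.

\medskip
Let $\Omega\subset\Cc^n$ be an irreducible bounded symmetric domain of rank $r$ in its Harish-Chandra realization. The case $r=1$ is the ball. Let $\Gamma\subset\Aut(\Omega)^0$ be either a torsion-free cocompact lattice or a neat arithmetic lattice, and let $X=\Gamma\backslash\Omega$. We write $X^*$ for the Baily--Borel compactification, so $X^*=X$ in the compact case, and $K$ for the usual ample extension to $X^*$ of the canonical bundle of $X$. Let $j_\gamma$ be the Jacobian determinant of $\gamma$. For a polynomial $F$ on $\Cc^n$ and an integer $m\geq2$, the Poincar\'e series
\begin{equation}\label{series}
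P_m(F)(z)=\sum_{\gamma\in\Gamma}F(\gamma z)\,j_\gamma(z)^m
\end{equation}
defines a section of $mK$ on $X$.

\begin{theorem}\label{main}
Suppose that
$$m\geq 12+18\lceil\log_2 r\rceil,$$
or that $\Omega$ is of type $IV$ and $m\geq 12$. Then the series $P_m(F)$ have no common zero, and they separate points and tangent vectors of $X$. In particular, on every compact ball quotient of every dimension, $mK$ is very ample for all $m\geq12$.
\end{theorem}

\begin{proof}
Let $x\in X$. By Proposition \ref{point} there is an effective $\Qq$-divisor $D\sim_\Qq cK$ on $X^*$, with $c<\frac m2-1$, which is log canonical at $x$ and has $\{x\}$ as a log canonical center. By Proposition \ref{embed}, the existence of such a divisor for each $x$ implies the statement.
\end{proof}

\begin{remark}
Curves of genus two show that $12$ cannot be replaced by $2$. We do not claim that $12$ is optimal, and for ball quotients of sufficiently large dimension our proof gives $m\geq7$, see Remark \ref{seven}. We do not know whether the dependence on $r$ can be removed. For non-compact $X$ we make no claim at the boundary.
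\end{remark}

\begin{remark}
If $H$ is very ample and $B$ is nef on a smooth projective $n$-fold, then $K+(n+2)H+B$ gives a projectively normal embedding whose ideal is generated by quadrics \cite{EL}. So the $m$-canonical model of a compact ball quotient is cut out by quadrics for $m\geq 12n+25$.
\end{remark}

The two propositions rest on two observations. The first is that a $d$-dimensional subvariety of an $n$-dimensional ball quotient has canonical degree at least $(n+1)^{d-1}$, even when $K$ is not divisible by $n+1$. This keeps $c$ bounded as $n$ grows. The second is that tangent vectors need no separate construction. From $D$ we get a function $f$ on $\Omega$ which vanishes at all points of an orbit but one, and then the series $P_m(hf^2)$, with $h$ affine linear, have arbitrary first jets.

\medskip
Several of the tools are borrowed. Cutting down log canonical centers, and specializing from a general point of a center, go back to \cite{AS}. The functional in \eqref{gibbs} is a finite version of the $H$-invariant of K-stability \cite{HL,BLXZ}, and the summation formula for multiplier ideals is used to prove its convexity in \cite{BLXZ}. To our knowledge, the idea of minimizing such a functional in freeness problems is due to \cite{OA}. We need a version that works inside a given center under numerical hypotheses, and we prove it in full. Poincar\'e series of products of $L^2$ forms appear in \cite{Ko}, following Gromov, and H\"ormander's estimate is applied to Poincar\'e series in \cite{Wu}.

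\section{Cutting down log canonical centers}
In this section $V$ is an integral complex projective variety, $x\in V$ is a smooth point, and $K$ is any ample line bundle on $V$. We put
$$\delta_d=\min\{K^d\cdot Z:\ Z\subset V\text{ irreducible of dimension }d,\ x\in Z\}.$$
Let $D$ be an effective $\Qq$-Cartier $\Qq$-divisor such that $(V,D)$ is log canonical (lc) at $x$. We denote by $e(D)$ the smallest dimension of an lc center through $x$, where $V$ itself counts as an lc center. Singularities of pairs are only considered on the smooth locus of $V$.

\begin{proposition}\label{cut}
Let $e=e(D)$, let $1\leq k\leq e$, and let $c>0$ be rational. Suppose that one of the following holds.
\begin{itemize}
\item[(a)] $c\,\delta_d^{1/d}>e\,(1+\frac1d)$ for all $k\leq d\leq e$.
\item[(b)] $k=e$ and $c\,\delta_e^{1/e}>e$.
\end{itemize}
Then there is an effective $G\sim_\Qq cK$ such that $(V,D+G)$ is lc at $x$ and $e(D+G)<k$.
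\end{proposition}

Part (b) is the step of Angehrn and Siu. Part (a) lowers the dimension by many units at once.

\medskip
All valuations below are quasi-monomial, and the trivial valuation is allowed. A valuation is \emph{through} $z$ if its center on $V$ contains $z$. We write $A(v)$ for the log discrepancy with respect to $(V,D)$, and $\Sigma$ for the simplex of vectors $q$ with $q_j\geq0$ and $\sum q_j=1$. Recall that $(V,D,\prod\fa_j^{t_j})$ is lc at $z$ if and only if $\sum t_jv(\fa_j)\leq A(v)$ for all $v$ through $z$. It suffices to test the divisors of one log resolution.

\medskip
We will use the summation formula \cite[Corollary 2]{JM}, which extends a formula of Takagi. For nonzero ideals on a smooth variety and $t,s>0$ it reads
\begin{equation}\label{sum}
\mathcal J\big((\fa_1+\dots+\fa_M)^t\,\fb^s\big)=\sum_{q\in\Sigma}\mathcal J\big(\fa_1^{tq_1}\cdots\fa_M^{tq_M}\,\fb^s\big).
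\end{equation}

\begin{lemma}\label{minimax}
Let $\fa_1,\dots,\fa_M$ be nonzero ideals and let $t>0$ be rational. Suppose that
$$P=\{q\in\Sigma:\ (V,D,\textstyle\prod\fa_j^{tq_j})\text{ is lc at }x\}$$
is not empty. Then for any real $c_1,\dots,c_M$ there is a valuation $v$ through $x$ such that
$$A(v)-tv(\fa_j)+c_j\leq\max_{q\in P}\sum_i q_ic_i\qquad\text{for all }j.$$
\end{lemma}

\begin{proof}
Shrink $V$ to a smooth neighborhood of $x$ with a log resolution $Y$ of $D$ and the $\fa_j$, such that the image of every stratum contains $x$. Let
$$\mu=\inf_v\ \max_j\ \big(A(v)-tv(\fa_j)+c_j\big),$$
where $v$ runs over the monomial valuations on $Y$. We are minimizing a piecewise linear function on finitely many polyhedral cones. It is bounded below by $\max_P\sum q_jc_j$, so the infimum is attained. We need to show that $\mu$ equals this bound. Both quantities are continuous in the $c_j$, so we may take the $c_j$ rational.

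\medskip
Suppose that $\max_P\sum q_jc_j<\gamma<\mu$ with $\gamma$ rational. Choose a small rational $\kappa>0$ such that the numbers $b_j$ defined by $1-tb_j=\kappa(c_j-\gamma)$ are positive. After replacing $\fa_j$ by $\fa_j^N$ and $t$ by $t/N$, we may assume that they are integers. On $V\times\mathbb A^1$, with coordinate $\tau$ on the second factor, consider the ideal $\mathfrak c=\sum_j\tau^{b_j}\fa_j$. It is monomial on $Y\times\mathbb A^1$, so log canonicity of $(V\times\mathbb A^1,D\times\mathbb A^1,\mathfrak c^t)$ can be tested on monomial valuations. The one that extends $v$ and gives $\tau$ the weight $b\geq0$ has log discrepancy
$$A(v)+b-t\min_j\big(v(\fa_j)+bb_j\big)=\max_j\big(A(v)-tv(\fa_j)+b\kappa(c_j-\gamma)\big).$$
For $b>0$ this is at least $b\kappa(\mu-\gamma)$, as we see by rescaling $v$. For $b=0$ it is nonnegative by continuity. So the triple is lc.

\medskip
Multiply $D$ and $t$ by $1-\epsilon$. The multiplier ideal becomes trivial, so one of the summands in \eqref{sum} is trivial at $(x,0)$. Letting $\epsilon\to0$, we obtain $q\in\Sigma$ for which $D\times\mathbb A^1$ together with $\prod(\tau^{b_j}\fa_j)^{tq_j}$ is lc at $(x,0)$. This implies $q\in P$ and $t\sum q_jb_j\leq1$. The last inequality says that $\sum q_jc_j\geq\gamma$, a contradiction.
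\end{proof}

We also need some standard counting estimates. For a finite nonempty set $C\subset\Nn^d$ put $\rho(C)=(d!\,\#C)^{1/d}$, and let $|a|$ be the sum of the coordinates of $a\in\Nn^d$.

\begin{lemma}\label{count}
\begin{itemize}
\item[(i)] The mean of $|a|$ over $C$ is at least $\frac d{d+1}\rho(C)-\frac d2$.
\item[(ii)] $\rho(C+C'+\{0,1\}^d)\geq\rho(C)+\rho(C')$.
\item[(iii)] If $Z\subset\Pp^N$ is integral, of dimension $d$ and of degree at least $\delta$, then its Hilbert function in degree $i\geq\delta$ is at least $\delta(i-\delta)^d/d!$.
\item[(iv)] If a graded module $Q$ over $\Cc[x_0,\dots,x_e]$ is generated by finitely many elements of degree $l_0$, then $\dim Q_l/\binom{l-l_0+e}{e}$ is non-increasing for $l\geq l_0$.
\end{itemize}
\end{lemma}

\begin{proof}
The set $C+[0,1]^d$ has volume $\#C$. Among subsets of $\Rr_{\geq0}^d$ of this volume, the simplex $|a|\leq\rho(C)$ has the smallest mean of $|a|$. This gives (i). The Brunn--Minkowski inequality for $C+[0,1]^d$ and $C'+[0,1]^d$ gives (ii).

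\medskip
For (iii), take a finite linear projection $Z\to\Pp^d$ and a linear form $\theta$ that gives a primitive element of the extension of function fields. Then $1,\theta,\dots,\theta^{\delta-1}$ are linearly independent over the coordinate ring of $\Pp^d$.

\medskip
For (iv), passing to an initial submodule and shifting degrees reduces us to the quotient of the polynomial ring by a monomial ideal. Count the pairs $(x^a,x_i)$ with $\deg x^a=l$ and $x_ix^a\neq0$ in $Q$, each with weight $a_i+1$. The total equals $(l+1)\dim Q_{l+1}$ and is at most $(l+e+1)\dim Q_l$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cut}]
The statement depends only on $cK$, so we may assume that $K$ is very ample. Let $R$ be the homogeneous coordinate ring of $V$. Let $W$ be an lc center through $x$ of dimension $e$, with homogeneous ideal $I\subset R$ and ideal sheaf $\mathcal I_W$. Take $l$ large, so that $I_l$ generates $\mathcal I_W$, and put
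$$t=c/l,\qquad M=\dim R_l/I_l.$$
By a \emph{flag} $F$ we mean a chain $R_l=F_1\supset\dots\supset F_M\supset F_{M+1}=I_l$ with one-dimensional quotients. Let $\fb_j=\fb_j(F)$ be the base ideal of $F_j$, for $1\leq j\leq M$. For a smooth point $z\in V$ consider the rational polytope
$$P_z(F)=\{q\in\Sigma:\ (V,D,\textstyle\prod\fb_j^{tq_j})\text{ is lc at }z\}.$$
We have $\fb_1=\Oo_V$. The zero set of each $\fb_j$ is a proper subset of $W$, so it contains no lc center through $x$. Hence $P_x(F)$ has a point with all coordinates positive.

\medskip
Simultaneous log resolution over a stratification of the space of pairs $(F,z)$ shows that only finitely many polytopes $P_z(F)$ occur. For fixed $q$, the condition $q\in P_z(F)$ is Zariski open in $(F,z)$. For rational $q$ this is the semicontinuity of log canonical thresholds \cite[\S9.5.D]{La}, and any $q$ can be replaced by a rational point that lies in exactly the same polytopes.

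\medskip
We will use the following perturbation of a valuation $v$ whose center $Z$ passes through $x$ and has dimension $d>0$. On some log resolution of $D$, the valuation $v$ is monomial along a stratum $S$. Take a general point of $S$, and let $z\in Z$ be its image. Choose $s_0,\dots,s_d\in R_1$ with $s_0(z)\neq0$ such that the functions $y_i=s_i/s_0$ are coordinates on $Z$ centered at $z$. Since $S\to Z$ is a submersion at the chosen point, the resolution has local coordinates $(u,y,w)$ there, where the $u_i$ define the divisors through $S$. The valuation $v$ has weights $(\alpha,0,0)$ with all $\alpha_i>0$. Let $v_\epsilon$ be obtained by giving each $y_i$ the weight $\epsilon>0$. Its center on $V$ is $z$, and
\begin{equation}\label{perturb}
A(v_\epsilon)=A(v)+\epsilon d.
\end{equation}

\medskip
We first prove (b). Apply this construction to a valuation $v$ with center $W$ and $A(v)=0$. For large $l$, a dimension count gives $s\in R_l\setminus I_l$ whose restriction to $W$ has multiplicity greater than $e/t$ at $z$. For a flag with $F_M=I_l+\Cc s$ and small $\epsilon$, we get $tv_\epsilon(\fb_M)>\epsilon e=A(v_\epsilon)$. Thus $(0,\dots,0,1)\notin P_z(F)$. The point $z$ is general in $W$ and the flag variety is proper, so $(0,\dots,0,1)\notin P_x(F)$ for some flag $F$. Let $t'<t$ be the log canonical threshold of its ideal $\fb_M$ at $x$ with respect to $(V,D)$. Take $t'$ times the average of many general members of $F_M$. This creates an lc center through $x$ inside the zero set of $\fb_M$, which has dimension less than $e$. We obtain $G$ by adding a divisor that misses $x$.

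\medskip
The proof of (a) takes four steps.

\medskip
\emph{Step 1: a lower bound near $x$.} Put $\Ent(q)=-\sum q_j\log q_j$ and
$$\eta=\min_F\ \max_{q\in P_x(F)}\Ent(q).$$
The pairs $(F,z)$ for which $P_z(F)$ contains a point of entropy at least $\eta$ form an open set, which contains all pairs $(F,x)$. By properness of the flag variety, it contains all $(F,z)$ with $z$ in some Zariski neighborhood $U$ of $x$. For any real $\lambda_j$, Jensen's inequality gives $\Ent(q)\leq\sum q_j\lambda_j+\log\sum\exp(-\lambda_j)$. Therefore
\begin{equation}\label{gibbs}
\eta\leq A(v)+\log\sum_{j=1}^M\exp\big(-tv(\fb_j(F))\big)
\end{equation}
for every flag $F$ and every valuation $v$ through a point of $U$.

\medskip
\emph{Step 2: an extremal valuation.} Fix a flag $F$ that attains the minimum $\eta$, and let $p$ maximize the entropy on $P_x(F)$. All $p_j$ are positive, since $P_x(F)$ has a point with positive coordinates and $-q\log q$ has infinite slope at $0$. Put $c_j=-\log p_j$. By the first order condition at $p$, the maximum of $\sum q_jc_j$ on $P_x(F)$ is $\eta$.

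\medskip
If $W\neq V$, we adjoin the ideal $\fb_0=\mathcal I_W$ and a number $c_0>\max_{j\geq 1}c_j$. This does not change the maximum, because $W$ is an lc center and so the new polytope lies in $q_0=0$. Lemma \ref{minimax} gives a valuation $v$ through $x$ with
$$A(v)-tv(\fb_j)+c_j\leq\eta\qquad\text{for all }j.$$
Exponentiating and summing over $j\geq1$ gives the reverse of \eqref{gibbs}. So equality holds in \eqref{gibbs} for $(F,v)$, and it holds above for each $j\geq1$. With $b=v(\fb_M)$, it follows that
\begin{equation}\label{place}
A(v)=t\sum_{j=1}^Mp_jv(\fb_j),\qquad v(\mathcal I_W)>b.
\end{equation}
When $W=V$ we read $v(\mathcal I_W)=\infty$.

\medskip
Let $Z\subset W$ be the center of $v$, and let $d=\dim Z$. Suppose that $d<k$. The equation $A(v)=t\sum q_jv(\fb_j)$ defines a nonempty face of $P_x(F)$, and we choose a rational point $p'$ on it. Let $G=t\sum p_j'G_j$, where $G_j$ is the average of many general members of $F_j$. Then $G\sim_\Qq cK$. By Bertini's theorem on a log resolution, $(V,D+G)$ is lc at $x$, and $Z$ is one of its lc centers. In this case we are done. It remains to show that $d\geq k$ is impossible when $l$ is large, so we now assume that $k\leq d\leq e$.

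\medskip
\emph{Step 3: vanishing at a general point of $Z$.} We claim that
\begin{equation}\label{ideal}
I_l=\{s\in R_l:\ v(s)>b\}.
\end{equation}
One inclusion follows from \eqref{place}. If $s\in F_i\setminus F_{i+1}$ with $i\leq M$ had $v(s)>b$, we could replace $F_j$ by $F_{j+1}+\Cc s$ for $i\leq j\leq M$. No $v(\fb_j)$ would decrease and $v(\fb_M)$ would increase, in contradiction with \eqref{gibbs}.

\medskip
Take coordinates $(u,y,w)$ for $v$ as above, with $z\in Z\cap U$. For an exponent $a=(a_u,a_y,a_w)$ put $\lambda(a)=\alpha\cdot a_u$. We order the exponents by $\lambda(a)$, then by $|a_y|$, then by total degree, and then lexicographically. For $0\neq s\in R_i$, let $\nu(s)$ be the least exponent in the power series of $s/s_0^i$, and let $\Lambda_i$ be the set of all these exponents. Then
$$\lambda(\nu(s))=v(s),\qquad\#\Lambda_i=\dim R_i,\qquad\Lambda_i+\Lambda_{i'}\subset\Lambda_{i+i'}.$$
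Define
$$\Theta(i)=\sum_{a\in\Lambda_i,\ \lambda(a)\leq b}\exp(-t\lambda(a)).$$
Here $t=c/l$ stays fixed as $i$ varies.

\medskip
By \eqref{ideal}, the set $\Lambda=\{a\in\Lambda_l:\lambda(a)\leq b\}$ has $M$ elements $a^1<\dots<a^M$, and the spaces $F'_j=\{s:\nu(s)\geq a^j\}\cup\{0\}$ form a flag. We have $v(\fb_j(F'))=\lambda(a^j)\geq v(\fb_j(F))$, because $F_j\not\subset F'_{j+1}$. So equality holds in \eqref{gibbs} for $(F',v)$ as well, that is, $\eta=A(v)+\log\Theta(l)$.

\medskip
A basis of $R_l$ with distinct values of $\nu$ shows that $v_\epsilon(\fb_j(F'))=\lambda(a^j)+\epsilon|a^j_y|$ for small $\epsilon$. Since $z\in U$, we may apply \eqref{gibbs} to $(F',v_\epsilon)$. We use \eqref{perturb} and differentiate at $\epsilon=0$ to get
\begin{equation}\label{mean}
\frac1{\Theta(l)}\sum_{a\in\Lambda}|a_y|\exp(-t\lambda(a))\leq\frac dt.
\end{equation}
Split $\Lambda$ into nonempty slices according to the value of $f=(a_u,a_w)$, and view each slice as a set $C_f\subset\Nn^d$. The function $\lambda$ has a constant value $\lambda_f$ on it. The numbers $\pi_f=\#C_f\exp(-t\lambda_f)/\Theta(l)$ add up to $1$. By \eqref{mean} and Lemma \ref{count}(i),
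\begin{equation}\label{slices}
\sum_f\pi_f\,\rho(C_f)\leq(d+1)\Big(\frac lc+\frac12\Big).
\end{equation}

\medskip
\emph{Step 4: the growth of $\Theta$.} Fix $\sigma>0$, independent of $l$, and put $i=\lfloor\sigma l\rfloor$. Let $C$ be the set of $\nu(s)$ for those $s\in R_i$ that do not vanish on $Z$. The restriction of $s/s_0^i$ to $S$ is pulled back from $Z$, so it is a power series in $y$ alone. Thus $C\subset\Nn^d$, and $\#C$ is the Hilbert function of $Z$ in degree $i$. Lemma \ref{count}(iii) gives $\rho(C)\geq\delta_d^{1/d}(i-\delta_d)$. Products of $s_0,\dots,s_d$ show that $\{0,1\}^d\subset\Lambda_d$. Hence $\Lambda_{l+i+d}$ contains $\Lambda+C+\{0,1\}^d$, and these additions do not change $f$. By Lemma \ref{count}(ii), Jensen's inequality and \eqref{slices},
\begin{equation}\label{lower}
\frac{\Theta(l+i+d)}{\Theta(l)}\geq\sum_f\pi_f\Big(1+\frac{\rho(C)}{\rho(C_f)}\Big)^d\geq\Big(1+\frac{\delta_d^{1/d}(i-\delta_d)}{(d+1)(l/c+1/2)}\Big)^d.
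\end{equation}

\medskip
For an upper bound, let $J_\theta\subset R$ be the homogeneous ideal of sections with $v>\theta$. Then for every $j$,
$$\Theta(j)=\exp(-tb)\dim(R/J_b)_j+\int_0^bt\exp(-t\theta)\dim(R/J_\theta)_j\,d\theta.$$
By \eqref{place}, all the rings $R/J_\theta$ that appear here are quotients of $R/I$. By Noether normalization, $(R/I)_{\geq l_0}$ is generated in degree $l_0$ over a polynomial ring in $e+1$ linear forms, for some $l_0$ that depends only on $W$. Lemma \ref{count}(iv) gives
\begin{equation}\label{upper}
\frac{\Theta(l+i+d)}{\Theta(l)}\leq\binom{l+i+d-l_0+e}{e}\Big/\binom{l-l_0+e}{e}.
\end{equation}

\medskip
The right hand sides of \eqref{lower} and \eqref{upper} depend on $v$ only through $d$. If some $d$ with $k\leq d\leq e$ occurred for infinitely many $l$, we would get in the limit
$$\Big(1+\frac{\sigma c\,\delta_d^{1/d}}{d+1}\Big)^d\leq(1+\sigma)^e\qquad\text{for all }\sigma>0.$$
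As $\sigma\to0$, this gives $c\,\delta_d^{1/d}\leq e(1+\frac1d)$, contrary to (a).
\end{proof}

\section{Degrees of subvarieties}
We return to $X=\Gamma\backslash\Omega$. Let $Z\subset X^*$ be an irreducible subvariety of dimension $d\geq1$ that meets $X$.

\medskip
A representation of the stabilizer of $0\in\Omega$ in $\Aut(\Omega)^0$ gives an automorphic vector bundle on $X$ with an invariant metric. When $X$ is not compact, we use the results of Mumford \cite[\S\S1, 3]{Mu}. Such a bundle extends to a smooth projective toroidal compactification $\overline X$ in such a way that the metric is good, and the extension of the canonical bundle is the pullback of $K$. A good metric has logarithmic growth along the boundary, and polynomials in Chern forms of good metrics represent the corresponding Chern classes. Goodness persists on a resolution $Z'\to\overline X$ of $Z$ on which the boundary is a normal crossing divisor. So in all cases, the Chern numbers of automorphic bundles on $Z'$ are the integrals of Chern forms over $Z\cap X$.

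\begin{lemma}\label{typeI}
If $\Omega$ is of type $I_{r,b}$ and $N=r+b$, then $K^d\cdot Z$ is a positive multiple of $N^{d-1}$. For the ball, $N=n+1$.
\end{lemma}

\begin{proof}
The stabilizer of $0$ is $(U(r)\times U(b))/U(1)$. For $k\in\Zz$, the Laurent polynomial
$$(t_1\cdots t_r)^k\,\big(t_1^{-rk}+\dots+t_N^{-rk}\big)$$
has degree zero and is invariant under $S_r\times S_b$. It is therefore a virtual character of the stabilizer, and it defines a virtual automorphic bundle $\mathcal E_k$.

\medskip
Let $E$ and $E'$ be the two tautological bundles on $\Omega$, of ranks $r$ and $b$. The Chern forms of $E\oplus E'$ of positive degree vanish. Indeed, invariant forms on $\Omega$ correspond to cohomology classes of the dual Grassmannian, where $E\oplus E'$ is topologically trivial. The tangent bundle is $\operatorname{Hom}(E,E')$, so $c_1(K)=Nc_1(E)$ as forms. It follows that $\operatorname{ch}(\mathcal E_k)=N\exp(kK/N)$. By Riemann--Roch,
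$$\chi(Z',\mathcal E_k)=N\int_{Z'}\exp(kK/N)\operatorname{td}(Z').$$
This is an integer valued polynomial in $k$, and its $d$-th difference is $N^{1-d}K^d\cdot Z$.
\end{proof}

The next estimate is not needed for the ball or for type $IV$.

\begin{lemma}\label{segre}
For every $\Omega$ we have $K^d\cdot Z>(d/4)^d$.
\end{lemma}

\begin{proof}
Let $B(\xi,\zeta)=-R(\xi,\bar\xi,\zeta,\bar\zeta)$, where $R$ now denotes the curvature tensor of the Bergman metric. We use the following standard facts \cite{Mok}. The function $B$ is symmetric, it is a semipositive Hermitian form in each variable, and $\sum_iB(\xi,e_i)=|\xi|^2$ for any orthonormal basis $e_i$. Also, $B(\xi,\cdot)$ is positive definite when $\xi$ is the sum of the root vectors of Harish-Chandra's maximal set of strongly orthogonal roots.

\medskip
Let $\kappa$ be the Chern form of $K$. Let $\theta_\xi$ be the $(1,1)$-form of $B(\xi,\cdot)$, normalized so that $\sum\theta_{e_i}=\kappa$. Let $\sigma_d$ be the Segre form of the cotangent bundle, that is, the complete symmetric polynomial $h_d$ in its Chern roots. For a standard complex Gaussian vector $\xi$ and any matrix $T$, the expectation $\mathbb E\langle T\xi,\xi\rangle^d$ equals $d!$ times $h_d$ of the eigenvalues of $T$. Applied to the curvature matrix, this gives $\sigma_d=\mathbb E(\theta_\xi^d)/d!$. So on a $d$-plane $\Pi$ with orthonormal basis $e_1,\dots,e_d$,
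$$0<\frac{\sigma_d|_\Pi}{\kappa^d|_\Pi}=\frac1{d!}\,\mathbb E\det\big(B(\xi,\cdot)|_\Pi\big)\leq\frac1{d!\,d^d}\,\mathbb E\Big(\sum_{i=1}^dB(\xi,e_i)\Big)^d.$$
The last sum is $\langle T\xi,\xi\rangle$, where $0\leq T\leq1$ and $\operatorname{tr}T=d$. The expectation is convex in $T$, so it is largest for a projection of rank $d$, where it equals $d!\binom{2d-1}d<d!\,4^d$. The integral of $\sigma_d$ over $Z\cap X$ is a positive integer, and therefore $1<(4/d)^dK^d\cdot Z$.
\end{proof}

\begin{proposition}\label{point}
For every $x\in X$ there is an effective $D\sim_\Qq cK$ on $X^*$ which is lc at $x$, has $\{x\}$ as an lc center, and satisfies $c<5+9\lceil\log_2r\rceil$. In type $IV$ we can take $c<5$.
\end{proposition}

\begin{proof}
We start from $D=0$ and apply Proposition \ref{cut} repeatedly to $V=X^*$, until $e=e(D)$ is zero. We call the number $c$ used in a step its cost.

\medskip
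We can pass from $e$ to at most $e/2$ at cost $9$. Indeed, if $d>e/2$, then by Lemma \ref{segre}
$$e\Big(1+\frac1d\Big)\leq2d+1-\frac1d\leq\frac{9d}4<9\,\delta_d^{1/d}.$$
After at most $\lceil\log_2r\rceil$ such steps we have $e\leq n/r$. It remains to reach $e=0$ at a total cost less than $5$.

\medskip
Suppose that $\Omega$ is of type $I_{r,b}$. Then $e\leq b<N$, and $\delta_d\geq N^{d-1}$ by Lemma \ref{typeI}. Put $k=\lceil\log_2N\rceil$. For $d\geq k$ we have $\delta_d^{1/d}\geq N/2$, so Proposition \ref{cut}(a) gives $e<k$ at cost $2+2/k$. We then use Proposition \ref{cut}(b). The step from dimension $d$ can be made at any rational cost greater than $dN^{1/d-1}$. Since $N>2^{k-1}$, it suffices to check that
\begin{equation}\label{five}
2+\frac2k+S_{k-1}<5,\qquad\text{where}\quad S_j=\sum_{d=1}^jd\,2^{j/d-j}.
\end{equation}
We have $S_0=0$, $S_1=1$, $S_2=2$ and $S_3=\frac74+\frac1{\sqrt2}<\frac52$. This settles $k\leq4$. Now let $j\geq4$. The logarithm of $d\,2^{j/d}$ is a convex function of $\log d$, so each term with $2\leq d\leq j$ is at most $\max(2^{1-j/2},j2^{1-j})=2^{1-j/2}$. Hence $S_j\leq1+(j-1)2^{1-j/2}\leq\frac52$, which proves \eqref{five} for $k\geq5$.

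\medskip
The other domains are listed in Table \ref{domains}. Here $p$ is the Fano index of the compact dual, so the canonical bundle of $\Omega$ is the $p$-th power of a line bundle $H$ that is homogeneous for a finite cover of $\Aut(\Omega)^0$. The center of the cover acts trivially on the $\mu$-th power of $H$, which therefore descends to $X$. With $q=p/\mu$, this gives $\delta_d\geq q^d$. The table shows that $q\geq\frac32$ and $e\leq n/r\leq\frac52q$. In type $IV$ we have $n=2q$, so the bound $e\leq\frac52q$ holds from the start and we omit the steps of cost $9$. Proposition \ref{cut}(a) with $k=2$ gives $e\leq1$ at cost $4$, and Proposition \ref{cut}(b) gives $e=0$ at cost $\frac34$.
\end{proof}

\begin{table}[htp]
\caption{Irreducible domains other than type $I$.}
\label{domains}
\begin{center}
$
\begin{array}{|l|c|c|c|c|c|}
\hline
\text{type}&n&r&p&\mu&n/q\\
\hline
II_g,\ g\geq5&g(g-1)/2&\lfloor g/2\rfloor&2g-2&4&g\\
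III_g,\ g\geq3&g(g+1)/2&g&g+1&2&g\\
IV_n,\ n\geq3&n&2&n&2&2\\
V&16&2&12&3&4\\
VI&27&3&18&2&3\\
\hline
\end{array}
$
\end{center}
\end{table}

\begin{remark}\label{seven}
For the ball we may instead take $k=\lceil(\log N)^2\rceil$. Then any rational total cost greater than $(1+\frac1k)N^{1/k}+1+k^2N^{-1/2}$ suffices, and this tends to $2$. So $c<\frac52$ for large $n$, and Proposition \ref{embed} applies to all $m\geq7$.
\end{remark}

\section{Construction of the Poincar\'e series}

\begin{proposition}\label{embed}
Let $m$ be an integer. Suppose that for every $x\in X$ there is an effective $D\sim_\Qq cK$ on $X^*$, with $c<\frac m2-1$, which is lc at $x$ and has $\{x\}$ as an lc center. Then the series $P_m(F)$ of polynomials $F$ have no common zero and separate points and tangent vectors of $X$.
\end{proposition}

\begin{proof}
Let $\beta(z)$ be the Bergman kernel of $\Omega$ on the diagonal. It is bounded below by a positive constant, $\log\beta$ is plurisubharmonic, and $\beta(\gamma z)|j_\gamma(z)|^2=\beta(z)$. Let $\mathcal A^1$ and $\mathcal A^2$ be the spaces of holomorphic functions on $\Omega$ that are integrable, respectively square integrable, with respect to $\beta^{1-m/2}dV$. For $F\in\mathcal A^1$ and a fundamental domain $\mathcal F$ we have
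$$\int_{\mathcal F}\sum_\gamma|F(\gamma z)|\,|j_\gamma(z)|^m\beta^{1-m/2}dV=\int_\Omega|F|\,\beta^{1-m/2}dV.$$
So \eqref{series} converges locally uniformly for all $F\in\mathcal A^1$, and it depends continuously on $F$. Polynomials are dense in $\mathcal A^1$, because $\Omega$ and $\beta$ are invariant under the circle action and the Fej\'er means of $F$ converge to $F$. The properties that we want are open conditions at any given point or pair of points. It is therefore enough to prove them for $P_m(\mathcal A^1)$.

\medskip
We claim that for each $z_0\in\Omega$ there is $f\in\mathcal A^2$ with
\begin{equation}\label{delta}
f(z_0)=1,\qquad f(\gamma z_0)=0\quad\text{for all }\gamma\neq1.
\end{equation}
Let $x\in X$ be the image of $z_0$, and write $D=\frac1l\operatorname{div}(s)$ with $s\in H^0(X^*,clK)$. Choose sections $g_i$ of some $l'K$ that generate the ideal of $\{x\}\cup(X^*\setminus X)$. We view $s$ and the $g_i$ as functions on $\Omega$ and put
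$$\varphi=\frac{1-\epsilon}l\log|s|^2+\sqrt\epsilon\,\log\sum|g_i|^2,\qquad c'=(1-\epsilon)c+\sqrt\epsilon\,l'.$$
For small $\epsilon>0$ we have $c'<\frac m2-1$. The function $\exp(-\varphi)$ is locally integrable on a punctured neighborhood of $z_0$, since $(1-\epsilon)D$ is klt near $x$. It is not integrable near any point of $\Gamma z_0$. Indeed, an lc place $E$ of $D$ with center $x$ now has log discrepancy $\epsilon\operatorname{ord}_E(D)-\sqrt\epsilon\operatorname{ord}_E(\mathfrak m_x)$, which is negative for small $\epsilon$. Finally, $\varphi-c'\log\beta$ is $\Gamma$-invariant and bounded above. In the non-compact case this holds because the metric has logarithmic growth and the $g_i$ vanish on the boundary.

\medskip
The function $\psi=\varphi+(\frac m2-1-c')\log\beta$ is plurisubharmonic, and $\beta^{1-m/2}$ is at most a constant multiple of $\exp(-\psi)$. Let $\chi$ be a smooth function that equals $1$ near $z_0$ and is supported in a small neighborhood of $z_0$. Then $\bar\partial\chi$ is square integrable with the weight $\exp(-\psi)$. Since $\Omega$ is bounded and pseudoconvex, H\"ormander's theorem \cite[Theorem 4.4.2]{Ho} gives a solution of $\bar\partial u=\bar\partial\chi$ with $\int_\Omega|u|^2\exp(-\psi)\,dV<\infty$. Near each point of $\Gamma z_0$ the function $u$ is holomorphic and the weight is not integrable, so $u$ vanishes at that point. Thus $f=\chi-u$ lies in $\mathcal A^2$ and satisfies \eqref{delta}.

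\medskip
Let $h$ be an affine linear function on $\Cc^n$. It is bounded on $\Omega$, so $hf^2\in\mathcal A^1$. By \eqref{delta}, each term of $P_m(hf^2)$ with $\gamma\neq1$ vanishes to order two at $z_0$. So $P_m(hf^2)$ has the same first jet at $z_0$ as $hf^2$, and this jet can be prescribed by the choice of $h$. This shows that the series have no common zero and separate tangent vectors.

\medskip
Now let $x\neq x'$ be points of $X$. It suffices to find a series that vanishes at exactly one of them. Choose a lift $z_0'$ of $x'$ and a function $f'$ as in \eqref{delta} for $z_0'$. If $f'$ vanishes at all lifts of $x$, then $P_m(f'^2)$ vanishes at $x$ and not at $x'$. Otherwise, choose a lift $z_0$ of $x$ with $f'(z_0)\neq0$, a function $f$ as in \eqref{delta} for $z_0$, and an affine linear $h$ with $h(z_0)=1$ and $h(z_0')=0$. Then $P_m(hff')$ vanishes at $z_0'$ and takes the value $f'(z_0)\neq0$ at $z_0$.
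\end{proof}

\end{document}
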